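\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
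\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\n}{\mathbf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}

\title{Selmer groups in non-abelian twist families over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the average size of the Selmer group of a finite Galois module as it is twisted by the $G$-extensions of a global function field. The group $G$ is an arbitrary finite group, the module is tame and has order prime to $2|G|$, and the constant field is fixed and sufficiently large. The answer is a sum of Tamagawa ratios weighted by quadratic Gauss sums. We give three applications. The first is a $G$-equivariant form of the Poonen--Rains moments for abelian varieties. The second is that all but a small proportion of the Artin twists of an elliptic curve vanish to the least possible order. The third is a function field case of the Koymans--Smith heuristic in which the Galois module varies.
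\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global field with absolute Galois group $G_K$, let $G$ be a finite group, and let $M$ be a finite abelian group with commuting actions of $G$ and $G_K$. Every $G$-extension $L/K$ determines a twist $M_L$, and one can ask for the average size of its Selmer group. When $G_K$ acts trivially on $M$, this is a question about class groups, and the Cohen--Lenstra--Martinet heuristics predict the answer. When $G=\Z/2\Z$ and $M$ is the torsion of a generic abelian variety, the Poonen--Rains heuristics \cite{PR} predict it. Over function fields with large constant field, Landesman and Levy proved the predicted moments in these two cases \cite{LL1,LL2}.

In this paper we answer the question over such function fields for every $G$ and every tame $M$ of order prime to $2|G|$. We assume nothing about the image of Galois, and we allow arbitrary local conditions at finitely many places. We first state the consequences for abelian varieties (\S\ref{s:intro-av}) and for Artin twists (\S\ref{s:intro-rank}), and then give the general formula (\S\ref{s:intro-main}).

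\subsection{Selmer groups of abelian varieties as Galois modules}\label{s:intro-av}

\begin{notation}\label{n:order}
Let $C$ be a smooth projective geometrically connected curve over $\F_q$, with function field $K$ of characteristic $p\nmid |G|$. A \emph{$G$-extension} is a geometrically connected $G$-torsor $L$ over $K$, up to isomorphism.

Fix a class function $w\colon G-\{1\}\to\Z_{>0}$ which is invariant under $g\mapsto g^a$ for $a$ prime to $|G|$. Assume that the elements on which $w$ is minimal generate $G$. The \emph{height} of $L$ is $\sum_v w(g_v)\deg v$, where $v$ runs over the ramified places and $g_v$ generates inertia at $v$. Taking $w=1$ orders extensions by the product of their ramified primes. For $G=S_d$, a suitable $w$ orders degree $d$ fields by discriminant. Densities, and the average $\mathbb E$, refer to extensions of height at most $X$ as $X\to\infty$.
\end{notation}

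We write $\Inj_G$ for the set of injective $G$-equivariant homomorphisms.

\begin{theorem}\label{t:av}
Let $\ell\nmid 2|G|$ be a prime, let $H$ be a finite $\Z_\ell[G]$-module with $H^G=0$, and let $r\ge1$. Suppose $q$ is prime to $\ell|G|$ and sufficiently large in terms of $|G|$, $|H|$ and $r$. Let $A/K$ be an abelian variety of dimension $r$ with a polarization of degree prime to $\ell$, such that $A[\ell]$ is tamely ramified and absolutely irreducible. Then
\[
\mathbb E\,\#\Inj_G\big(H,\Sel_{\ell^\infty}(A/L)\big)=\#(\Sym^2H)^G .
\]
\end{theorem}

The condition $H^G=0$ discards the summand $\Sel_{\ell^\infty}(A/K)$, which does not depend on $L$.

\begin{remark}
For $G=\Z/2\Z$ these are the Poonen--Rains moments. Ellenberg and Landesman \cite{EL} obtained them after a further limit $q\to\infty$, and Landesman and Levy \cite[Theorem 1.1.4]{LL2} obtained them for fixed large $q$. Both papers use a big monodromy theorem. They require $\ell>2r+1$, a place of multiplicative reduction with toric rank one, and component groups of order prime to $\ell$. Theorem~\ref{t:av} needs none of these conditions.
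\end{remark}

\subsection{Ranks of Artin twists}\label{s:intro-rank}

For an elliptic curve $E/K$, one expects an irreducible representation $\rho$ of $G$ to occur in $E(L)\otimes\mathbb C$, for almost all $L$, only when a root number forces it to. We prove this up to an error which tends to $0$ as $q$ grows.

\begin{theorem}\label{t:rank}
Let $\epsilon>0$. Suppose $q$ is prime to $6|G|$ and sufficiently large in terms of $|G|$, $\epsilon$ and the genus of $C$. Let $E/K$ be any non-isotrivial elliptic curve. Outside a set of $G$-extensions $L$ of upper density at most $\epsilon$, the following hold for every nontrivial irreducible complex representation $\rho$ of $G$.
\begin{enumerate}
\item If $\rho$ is not orthogonal, or if $L(E,\rho,s)$ has root number $+1$, then $L(E,\rho,1)\ne0$ and $\rho$ does not occur in $E(L)\otimes\mathbb C$.
\item Otherwise $\rho$ occurs at most once in $E(L)\otimes\mathbb C$. If $q$ is also large in terms of the degree of $j(E)$, then $L(E,\rho,s)$ has a simple zero at $s=1$.
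\end{enumerate}
\end{theorem}

For example, if $|G|$ is odd, then $E(L)$ and $E(K)$ have the same rank for a proportion at least $1-\epsilon$ of $G$-extensions. We do not prove that the exceptional set has density zero.

\begin{remark}
For cyclic $G$ the expectation above is due to David, Fearnley and Kisilevsky \cite{DFK}. Cowland Kellock and Dokchitser \cite[Conjecture 4.3]{CD} state the companion conjecture in which $L$ is fixed and $E$ varies. Katz \cite{Ka} treats cyclic twists of fixed conductor degree as $q\to\infty$. Smith's method \cite{Sm} gives density one statements for twists of prime degree $\ell$. It uses that such twists do not change a suitable torsion module, and there is no counterpart of this when, say, $G$ is non-abelian simple. The use of torsion moments to prove non-vanishing goes back to \cite{ELS}.
\end{remark}

\subsection{The general formula}\label{s:intro-main}

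\begin{notation}\label{n:main}
Let $S$ be a nonempty finite set of places of $K$ and let $U=C-S$. Let $M$ be a finite $G\times G_K$-module of order prime to $2p|G|$ with $M^G=0$. Assume $M$ is unramified on $U$ and tamely ramified along $S$. For each $v\in S$ fix a $G$-torsor $P_v$ over $K_v$ and a subgroup $\cL_v\subset H^1(K_v,M_{P_v})$.

A \emph{marking} of a $G$-extension $L$ is a choice of isomorphisms $L\otimes K_v\simeq P_v$ for $v\in S$. For marked $L$, let $\Sel(M_L)\subset H^1(K,M_L)$ consist of the classes that are unramified on $U$ and lie in $\cL_v$ for $v\in S$.

Fix compatible primitive roots of unity in $\overline{\F}_q$. Each geometric branch point of $L$ then has a \emph{color}, which is one of the nontrivial conjugacy classes $\bar c_1,\dots,\bar c_\upsilon$ of $G$. The \emph{type} $\n=(n_1,\dots,n_\upsilon)$ of $L$ records the number of geometric branch points in $U$ of each color. Put $|\n|=\sum n_i$. Let $m(\n)$ be the largest $m$ such that the classes $\bar c_i$ with $n_i\ge m$ generate $G$. Let $\cF_\n$ be the set of marked $G$-extensions of type $\n$.

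For a $G\times G_K$-submodule $N\subset M$, let $\cL_v(N)\subset H^1(K_v,N_{P_v})$ be the preimage of $\cL_v$. Let $\Alt(N)$ be the group of $G$-invariant, $G_K$-equivariant alternating pairings $b\colon N\times N\to (K^{\rm sep})^\times$. Such a pairing gives a quadratic form $Q_{b,v}(x)=\inv_v(x\cup_bx)\in\Q/\Z$ on $H^1(K_v,N_{P_v})$.
\end{notation}

\begin{theorem}\label{t:main}
Suppose $q$ is sufficiently large in terms of $|G|$ and $|M|$ only. As $m(\n)\to\infty$ through types with $\cF_\n\neq\emptyset$,
\begin{equation}\label{e:main}
\frac1{\#\cF_\n}\sum_{L\in\cF_\n}\#\Sel(M_L)\ \longrightarrow\
\sum_{N\subset M}\ \sum_{b\in\Alt(N)}\ \prod_{v\in S}\frac{\sum_{x\in\cL_v(N)}e^{2\pi iQ_{b,v}(x)}}{\#H^0(K_v,N_{P_v})}.
\end{equation}
\end{theorem}

We prove this in \S\ref{s:proof}, along with a finer statement on the local components of Selmer classes. The proof of Lemma~\ref{l:order} shows that there are many types with $\cF_\n\ne\emptyset$ when the $P_v$ are trivial. The term $b=0$ in \eqref{e:main} is the \emph{Tamagawa ratio}
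\[
\cT(N)=\prod_{v\in S}\frac{\#\cL_v(N)}{\#H^0(K_v,N_{P_v})}.
\]

\begin{example}
Let $G=\Z/2\Z$ act by $-1$ on $M=E[\ell]$, with the Kummer local conditions. Then $\Alt(M)$ consists of the $\ell$ powers of the Weil pairing, and each $\cL_v$ is isotropic. The limit is $1+\ell$ if $E$ has no $\ell$-isogeny. It is $1+\cT(N)+\ell$ if $E$ has exactly one, with kernel $N$.
\end{example}

Koymans and Smith \cite[\S2]{KS} predict that in natural families of Galois modules, the moments of the Selmer group are comparable to those of the largest Tamagawa ratio of a submodule. They work over $\Q$, and prove this when the Galois module is constant and only the local conditions vary. Theorem~\ref{t:main} gives the function field analog for our families, where the module itself varies.

\begin{corollary}\label{c:ks}
Let $\kappa\ge1$ be an integer, let $q$ be large in terms of $|G|$, $|M|$ and $\kappa$, and put $\cT_{\max}=\max_{N\subset M}\cT(N)$. Then the average of $(\#\Sel(M_L)/\cT_{\max})^\kappa$ over $\cF_\n$ has a limit as $m(\n)\to\infty$. The limit is at least $1$, and is bounded above in terms of $|M|$ and $\kappa$ alone.
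\end{corollary}

\begin{remark}
Each ingredient of \eqref{e:main} has a precedent. Sums over submodules governed by Tamagawa ratios occur in Smith's work on constant modules \cite{Sm}, and the average of $1+\cT$ occurs for $3$-isogenies in \cite{BKLOS}. Alternating pairings account for the effect of roots of unity on class groups \cite{SW}. The sum over $b$ is analogous to the sum over Brauer classes in the constant for Malle's conjecture predicted by Loughran and Santens \cite{LS}. Santens \cite{San} proved that prediction over $\F_q(t)$ for group schemes coming from $\F_q$. He points out that the obstacle to going further is the action of Frobenius on the components of more general Hurwitz spaces.
\end{remark}

\subsection{Summary of the proofs}

A Selmer class comes from a unique smallest submodule $N$, and together with $L$ it defines a torsor under the non-constant group scheme $N\rtimes G$. We therefore compare two Hurwitz spaces, one for $N\rtimes G$ and one for $G$. By the theorems of Landesman and Levy \cite{LL2}, all relevant components defined over $\F_q$ have about the same number of points. So the problem is to count components.

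We never classify the components for $G$. We show only that the components over a given one form a torsor under a quotient of $\wedge^2N$. They are distinguished by the obstruction to lifting to a Heisenberg group, a relative form of the lifting invariant of Ellenberg, Venkatesh and Westerland \cite{Wo}. This torsor is built from the local data along $S$ alone. Frobenius has a fixed point on it exactly when $\sum_vQ_{b,v}(x_v)=0$ for all $b$, which produces the Gauss sums.

\subsection{Outline}

In \S\ref{s:framed} we introduce the topological Hurwitz spaces. We determine their components in \S\ref{s:comp} and their stable homology in \S\ref{s:hom}. We prove Theorem~\ref{t:main} in \S\ref{s:count}, give the applications in \S\ref{s:app}, and list some questions in \S\ref{s:q}.

\section{Framed covers}\label{s:framed}

In this section we define the spaces we need and describe three kinds of paths in them.

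\subsection{Definitions}

\begin{notation}\label{n:top}
Let $\Delta$ be a finite group and let $N$ be a finite $G\times\Delta$-module of order prime to $2|G|$ with $N^G=0$. Put $\Gamma=N\rtimes G$ and $\Omega=N\rtimes(G\times\Delta)$. Let
\[
c_i=\{(y,g): g\in\bar c_i,\ y\in(1-g)N\}\subset\Gamma .
\]
This is a single conjugacy class of $\Gamma$, stable under $\Omega$, and each of its elements is $N$-conjugate to its image in $G$. Since $N_G=0$, if some of the $\bar c_i$ generate $G$, then the corresponding $c_i$ generate $\Gamma$. Given a type $\n$, call the color $i$ \emph{large} if $n_i\ge m(\n)$, and \emph{small} otherwise.

Let $\Sigma$ be a compact connected oriented surface of genus $\mathsf g$ with boundary circles $\partial_0,\dots,\partial_f$ and base points $*_j\in\partial_j$. We write $\Pi$ for the fundamental groupoid on these base points. Fix a homomorphism $\varphi\colon\Pi(\Sigma)\to\Delta$ that is surjective on $\pi_1(\Sigma,*_0)$, and lifts $\beta_j\in\Omega$ of $\varphi(\partial_j)$.
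\end{notation}

\begin{definition}
A \emph{framed cover} of type $\n$ consists of a set $D$ of interior points of $\Sigma$, with $n_i$ points of color $i$, and a lift $\Pi(\Sigma-D)\to\Omega$ of $\varphi$. We require that the lift send $\partial_j$ to $\beta_j$, and send meridians of color $i$ into $c_i$. The cover is \emph{full} if $\pi_1(\Sigma-D,*_0)\to\Omega$ is surjective.

Framed covers form a finite covering space $\Hur^N_\n$ of the colored configuration space $\Conf_\n(\Sigma)$. Reduction modulo $N$ gives a map $\Hur^N_\n\to\Hur^0_\n$.
\end{definition}

Cut $\Sigma$ into a polygon along $2\mathsf g$ loops at $*_0$ and arcs from $*_0$ to $*_1,\dots,*_f$. Call these the \emph{edges}, and place $D$ inside the polygon. A framed cover is then given by its \emph{labels} $x_1,\dots,x_n$, the values on standard meridians, and by the tuple $t=(t_k)=(a_i,b_i,u_j)$ of its values on the edges. Each $t_k$ ranges over a fixed coset of $\Gamma$. We write $T$ for the set of all such $t$. The only constraint is
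\begin{equation}\label{e:rel}
x_1\cdots x_n=\beta_0\prod_{j=1}^fu_j\beta_ju_j^{-1}\prod_{i=1}^{\mathsf g}[a_i,b_i].
\end{equation}

\subsection{Moves}

Each of the following operations comes from a loop in $\Conf_\n(\Sigma)$, and so preserves components.

\begin{enumerate}
\item[(M1)] \emph{Braiding in the polygon.} This is the usual braid action on the labels. It fixes $t$.
\item[(M2)] \emph{Carrying a block.} Suppose some consecutive labels have product $1$. Carry a disc containing those points around a loop in the complement of the other points. This conjugates the block by the monodromy of the loop. Nothing else changes, since the cover is trivial on the boundary of the disc.
\item[(M3)] \emph{Pushing across an edge.} Move the last point once across the $k$th edge, in either direction, and return it to its position. This changes only $x_n$ and $t_k$. It replaces $t_k$ by $z^{\pm1}t_k$, with sign given by the direction, where $z$ is the meridian of the point read along the edge. We have $z=hx_nh^{-1}$, where $h$ is the value on part of the boundary of the polygon. In particular, $h$ does not depend on $x_n$.
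\end{enumerate}

The next lemma is the block argument of Conway and Parker; see the appendix to \cite{FV}.

\begin{lemma}\label{l:blocks}
Suppose $m(\n)>|\Gamma|^3$. Any full cover can be moved to one whose labels include every element of every large class $c_i$. This can be done using only (M1), and (M2) for blocks of $|\Gamma|$ equal labels.
\end{lemma}

\begin{proof}
Take the large colors in turn. Among the labels of that color, some value occurs more than $|\Gamma|^2$ times. Use (M1) to gather these labels, unchanged, next to those gathered earlier. We obtain $|\Gamma|$ blocks of $|\Gamma|$ equal labels, with at least one copy left over. Because of the left over copies, the cover remains full when all blocks are deleted. Hence (M2) conjugates each block by any element of $\Omega$ we like. As $|c_i|\le|\Gamma|$, there are enough blocks.
\end{proof}

\section{Components}\label{s:comp}

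The main result of this section is Proposition~\ref{p:comp}, which describes the full components of $\Hur^N_\n$ over a fixed component of $\Hur^0_\n$. For untwisted covers of surfaces, stable components were classified by Samperton \cite{Sam}.

\subsection{The case of a disc}

Let $c$ be a union of conjugacy classes generating a finite group $\Gamma$. Let $\cU(c)$ be the group with generators $[x]$ for $x\in c$ and relations $[x][y][x]^{-1}=[xyx^{-1}]$. The map $\cU(c)\to\Gamma$ is a central extension, and $\cU(c)^{\rm ab}$ is free on the classes in $c$. We call the image of an element in $\cU(c)^{\rm ab}$ its degree.

\begin{theorem}[{\cite[Theorem 3.1]{Wo}}]\label{t:cp}
There is an $m_0$ such that $(x_1,\dots,x_n)\mapsto[x_1]\cdots[x_n]$ is a bijection from braid orbits of tuples that generate $\Gamma$ and have at least $m_0$ entries in each class, onto the elements of $\cU(c)$ of degree at least $m_0$ in each class.
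\end{theorem}

We will use the following consequence, obtained by dividing by the class of a word in $\cU(c)$.
\begin{enumerate}
\item[$(*)$] A generating tuple with enough entries in each class can be braided so that it ends in any prescribed word of bounded length, and so that the remaining entries still generate.
\end{enumerate}

Now return to Notation~\ref{n:top}. Let $\bar c$ be a union of classes $\bar c_i$ generating $G$, and let $c$ be the union of the corresponding $c_i$.

\begin{lemma}\label{l:theta}
The map $\cU(c)\to\cU(\bar c)\times_G\Gamma$ is surjective, and its kernel $\Theta$ is central. Taking commutators of lifts defines a $\Delta$-equivariant surjection $(\wedge^2N)_G\to\Theta$.
\end{lemma}

\begin{proof}
The inclusion $\bar c\subset c$ splits $\cU(c)\to\cU(\bar c)$, so $\cU(c)=\widetilde N\rtimes\cU(\bar c)$. The element $[(y,g)][(0,g)]^{-1}$ of $\widetilde N$ maps to $y$, and these $y$ generate $N$. Thus $\widetilde N$ is a central extension of $N$ by $\Theta$, which proves the first assertion.

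It remains to see that $\Theta=[\widetilde N,\widetilde N]$. The kernel of $\cU(\bar c)\to G$ is central in $\cU(c)$, so $G$ acts on $\widetilde N^{\rm ab}$. Since $\cU(c)$ and $\cU(\bar c)$ have the same abelianization, $(\widetilde N^{\rm ab})_G=0$. We get an exact sequence
\[
H_1(G,N)\to\Theta/[\widetilde N,\widetilde N]\to(\widetilde N^{\rm ab})_G=0 .
\]
The first term vanishes because $|N|$ is prime to $|G|$.
\end{proof}

\subsection{The Heisenberg invariant}

Put $B=(\wedge^2N)_{G\times\Delta}$. Let $\widehat N$ be the set $N\times B$ with the product
\[
(y,a)(y',a')=(y+y',\,a+a'+\tfrac12\,y\wedge y').
\]
Put $\widehat\Gamma=\widehat N\rtimes G$ and $\widehat\Omega=\widehat N\rtimes(G\times\Delta)$. The subgroup $B$ is central in $\widehat\Omega$. Each $x\in c_i$ has order prime to $|B|$, and so has a unique lift $\hat x\in\widehat\Gamma$ of the same order.

\begin{definition}\label{d:inv}
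Let $\Lambda$ be the set of tuples $\lambda=(\hat\beta_0,\dots,\hat\beta_f)$ of lifts of the $\beta_j$ to $\widehat\Omega$. It is a torsor under $B^{f+1}$. Let $\fB$ be its quotient by the kernel of the sum map $B^{f+1}\to B$, so that $\fB$ is a $B$-torsor.

A framed cover \emph{admits} $\lambda$ if it lifts to a homomorphism $\Pi(\Sigma-D)\to\widehat\Omega$ with boundary values $\hat\beta_j$ and with meridians of the form $\hat x$.
\end{definition}

A cover admits $\lambda$ exactly when \eqref{e:rel} holds for the $\hat x_i$ and $\hat\beta_j$. The choice of lifts of the $t_k$ does not matter, because $B$ is central. Hence the admitted $\lambda$ form one element of $\fB$, which we call the \emph{invariant} of the cover. It is constant on components.

\begin{proposition}\label{p:comp}
Suppose $m(\n)$ is sufficiently large, and let $\bar Z$ be a full component of $\Hur^0_\n$. The invariant is a bijection from the set of full components of $\Hur^N_\n$ over $\bar Z$ to $\fB$.
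\end{proposition}

\begin{proof}
Let $c$ be the union of the large classes. The rule $[x]\mapsto\hat x$ defines a homomorphism $\cU(c)\to\widehat\Gamma$, which restricts to a map $\Theta\to B$. The composite $(\wedge^2N)_G\to\Theta\to B$ is the natural quotient map. By Lemma~\ref{l:theta},
\begin{equation}\label{e:coinv}
\Theta_\Delta\xrightarrow{\ \sim\ }B .
\end{equation}

We first prove injectivity. Take two full covers over $\bar Z$ with the same invariant. After moving one of them, we may assume they agree modulo $N$.

\emph{Step 1: removing the small colors.} Delete a disc around each point of small color, and put a base point on each new boundary circle. Every element of $c_i$ is $N$-conjugate to its image in $G$. So we can extend both covers to the new base points in such a way that they still agree modulo $N$ and the new boundary values lie in $G$. They are then full framed covers of the smaller surface, with the same boundary values and the same invariant. A path joining them there is also a path in $\Hur^N_\n$. We may therefore assume that all labels lie in $c$.

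Define the \emph{state} of a cover to be $(u,t)$, where $u=[x_1]\cdots[x_n]\in\cU(c)$. Define its \emph{reduced state} to be the image of $u$ in $\cU(\bar c)$, together with $t$ modulo $N$. The element $[g]^{|\Gamma|}\in\cU(\bar c)$ is central, so it depends only on the class of $g$. Thus the moves of Lemma~\ref{l:blocks} preserve the reduced state. We may assume that both covers have labels generating $\Gamma$, and that they have the same reduced state.

\emph{Step 2: matching the edge values.} Fix an edge $k$ and elements $z,z'\in c$ with the same image in $G$. By $(*)$, we can choose the last label so that (M3) multiplies $t_k$ by $z$. Perform this push. Then use $(*)$ to replace the new last label by the one for which the reverse push multiplies $t_k$ by $z'^{-1}$, and perform the reverse push.

The replacement does not change the image in $G$ of the last label. It therefore does not change the class in $\cU(\bar c)$ of the first $n-1$ labels either. So the reverse push restores the reduced state. The net effect on $t$ is $t_k\mapsto z'^{-1}zt_k$, and the labels still generate. The elements $z'^{-1}z$ generate $N$, so we can make the two tuples $t$ equal.

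By \eqref{e:rel}, the two products of labels are now equal. The states are thus $(u,t)$ and $(u\theta,t)$ for some $\theta\in\Theta$. Since the invariants agree, $\theta$ maps to $0$ in $B$.

\emph{Step 3: passing to coinvariants.} We claim that for all $u$ of the given degree, $\theta\in\Theta$ and $\delta\in\Delta$, covers with generating labels and states $(u\theta,t)$ and $(u\,\delta(\theta),t)$ lie in the same component. Put $\zeta=\prod_{x\in c}[x]^{m_0|\Gamma|}$, which is central and $\Delta$-invariant. By Theorem~\ref{t:cp}, the element $\zeta\theta$ is the class of a word $y$ of bounded length, and $y$ has product $1$. By $(*)$, we may assume that the labels end in $y$. Carry $y$ around a loop whose monodromy maps to $\delta$. As $\Gamma$ acts trivially on $\Theta$, the class of the block becomes $\zeta\,\delta(\theta)$. The claim now follows from Theorem~\ref{t:cp}. Together with \eqref{e:coinv}, it proves injectivity.

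For surjectivity, use Lemma~\ref{l:blocks} to choose a point of $\bar Z$ whose large labels generate $G$. Remove the small colors as in Step 1, and lift the edge values to any $t\in T$. By Lemma~\ref{l:theta}, some $u\in\cU(c)$ lifts both the class of the labels in $\cU(\bar c)$ and the right side of \eqref{e:rel}. By Theorem~\ref{t:cp}, for each $\theta\in\Theta$ there is a cover with generating labels and state $(u\theta,t)$, and it lies over $\bar Z$. By \eqref{e:coinv}, these covers realize every invariant.
\end{proof}

\section{Stable homology}\label{s:hom}

In this section we extract what we need from the results of Landesman and Levy.

\subsection{Hurwitz modules}

A finite \emph{Hurwitz module} $\cS$ over a rack $c$ is a finite set $T_0$ with compatible actions of the braid groups of a surface on the sets $c^n\times T_0$ \cite[Definition 2.1.1]{LL2}. The surface has one boundary circle and any number of punctures. The \emph{$\cS$-components} of $c$ are its orbits under the rack operation and under pushing a point along loops. The module defines covers $\Hur^{c,\cS}$ of configuration spaces, and $\CHur^{c,\cS}$ is the union of the components that lie in no proper submodule $(c',\cS')$.

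For an $\cS$-component $c_1$ there is a quotient module $\cS/c_1$ over the rack $c/c_1$ of orbits of $c_1$ on $c$ \cite[Definition 2.3.2]{LL2}. Its underlying set is a quotient of $T_0$. When $c_1$ is a single point, it is the quotient of $T_0$ by all pushes of that label.

The following theorem concerns \emph{bijective} modules. This is a condition on the maps $c\to c$ and $T_0\to T_0$ obtained by pushing one point along a loop \cite[Definition 2.1.2]{LL2}. It holds when $c$ is a union of conjugacy classes in a finite group and $T_0$ is the set of homomorphisms from the surface group to that group \cite[Example 2.1.3]{LL2}.\footnote{For these modules, which are also the ones used in \cite[\S9]{LL2}, the condition should be read for the standard simple loops, suitably oriented. Our verification below applies to each loop separately.} It passes to the quotients $\cS/c_1$ by \cite[Lemma 2.3.5]{LL2}.

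\begin{theorem}[{\cite[Theorems 1.4.8 and 1.4.9]{LL2}}]\label{t:ll}
Let $\cS$ be a finite bijective Hurwitz module over $c$, with $\cS$-components $c_1,c_2,\dots$. There are constants $I$ and $J$, depending only on $|c_1|$ and the orders of the elements of $c_1$ acting on $c$, such that the following hold for $n_1>Ii+J$.
\begin{enumerate}
\item $H_i(\CHur^{c,\cS}_{n_1,n_2,\dots};\Q)\simeq H_i(\CHur^{c,\cS}_{n_1+1,n_2,\dots};\Q)$.
\item The map from a component of $\CHur^{c,\cS}_{n_1,n_2,\dots}$ to its image in $\CHur^{c/c_1,\cS/c_1}$ is an isomorphism on $H_i(-;\Q)$.
\end{enumerate}
\end{theorem}

\subsection{Application to framed covers}

\begin{proposition}\label{p:hom}
There are constants $I,J,C_0$ depending only on $|\Gamma|$ with the following properties.
\begin{enumerate}
\item If $Z\subset\Hur^N_\n$ is a full component and $m(\n)>Ii+J$, then the map $H_i(Z;\Q)\to H_i(\Conf_\n(\Sigma);\Q)$ is an isomorphism.
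\item For every $\n$, let $Y\subset\Hur^N_\n$ be the union of the components whose monodromy surjects onto $G$. Then $\dim H_i(Y;\Q)=O(C_0^i)$, with implied constant independent of $\n$ and $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ be the union of the $c_i$ with $n_i>0$. Regard $\partial_1,\dots,\partial_f$ as punctures and drop the condition at $\partial_0$. Framed covers then define a Hurwitz module $\cS$ over $c$ with $T_0=T$, and $\Hur^N_\n$ is a union of components of $\Hur^{c,\cS}$.

The map $t\mapsto(a_i,b_i,u_j\beta_ju_j^{-1})$ sends $\cS$ onto a submodule of the module attached to the group $\Omega$. It is a torsor under the product of the centralizers in $\Gamma$ of $\beta_1,\dots,\beta_f$, and this group action commutes with braids. A push acts on labels just as it does downstairs. On $T$ it is an equivariant map of torsors, so it is bijective whenever it is bijective downstairs. Hence $\cS$ is bijective.

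(1) The $\cS$-components are the $c_i$. By Lemma~\ref{l:blocks}, the rack of any submodule containing $Z$ contains the large classes. They generate $\Gamma$, so this rack is all of $c$. By (M3), pushes of large labels act transitively on $T$. Therefore $Z\subset\CHur^{c,\cS}$. The same then holds for the image of $Z$ in any quotient module.

Now apply Theorem~\ref{t:ll}(2) successively to each large color. Since the large classes generate $\Gamma$, the resulting rack has one point for each color. Apply the theorem once more to each large color. This divides $T$ by all pushes of large labels, and so collapses it to a point. The final space is $\Conf_\n(\Sigma)$. At each step, the constants are bounded in terms of $|\Gamma|$.

(2) Each component $Z\subset Y$ lies in $\CHur^{c',\cS'}$ for one of finitely many submodules $(c',\cS')$. Take a point of $Z$, with monodromy group $\Omega'\subset\Omega$.

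Two of its labels $z,z'$ of the same color are conjugate in $\Omega'$. Indeed, $\Omega'$ surjects onto $G$, so we may assume they have the same image in $G$. They then generate complements to $\Omega'\cap N$ in $(\Omega'\cap N)\langle z\rangle$, and the Schur--Zassenhaus theorem applies.

The group $\Omega'$ is generated by the labels and the values on the standard loops of the surface. Pushing a point along such a loop conjugates its label by that value, up to conjugation by the label itself. So conjugation by $\Omega'$ preserves the $\cS'$-components. Consequently all labels of one color lie in one $\cS'$-component. Thus $Y$ is contained in a bounded number of spaces $\CHur^{c',\cS'}_{\n'}$, each with at most $|G|$ nonzero entries in $\n'$.

By Theorem~\ref{t:ll}(1), in computing $H_i$ of such a space we may assume that it has $k\le|G|(Ii+J+1)$ branch points. Cut the surface into a rectangle along $2\mathsf g+f$ arcs, and stratify by the number of points on each arc and by the Fox--Neuwirth cells of the rectangle. This partitions the configuration space into at most $(k+1)^{2\mathsf g+f}2^k$ cells. The cover has degree at most $|\Gamma|^k|T|$, so the bound follows from Poincar\'e duality.
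\end{proof}

\section{Counting points}\label{s:count}

We now use Notation~\ref{n:main}. Let $\Delta$ be the image in $\operatorname{Aut}(M)$ of the geometric fundamental group of $U$. Let $\Sigma$ have the genus of $C$, with one boundary circle for each point of $S(\overline\F_q)$. For a submodule $N\subset M$, the group $G_K$ acts on $\Gamma$, $\widehat\Gamma$ and $B$. We regard them as finite \'etale group schemes over $U$. They are tame along $S$, and $B$ is geometrically constant.

\subsection{Hurwitz schemes}

\begin{lemma}\label{l:scheme}
Let $\mathcal G$ be a finite \'etale group scheme over $U$ of order prime to $p$, tame along $S$. Fix $\mathcal G$-torsors $R_v$ over $K_v$ for $v\in S$. There is a finite \'etale cover of $\Conf_n(U)$ parameterizing a divisor $D$, a $\mathcal G$-torsor on $U-D$, and isomorphisms of this torsor with the $R_v$. Its geometric components and their $\ell$-adic cohomology agree with those of the corresponding space of framed covers of $\Sigma$. This comparison is compatible with homomorphisms of group schemes and with the maps to configuration spaces. The same holds for data defined over $\overline\F_q$.
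\end{lemma}

\begin{proof}
Lift $(C,S)$ to the Witt vectors. Tame covers lift uniquely, so $\mathcal G$ lifts. For a sufficiently divisible $e$ prime to $p$, all the torsors in question extend to the $e$th root stack along $S$. Each $R_v$ then amounts to a torsor on a residual gerbe, which also lifts uniquely, and a marking is an isomorphism on these gerbes. So the moduli problem is defined over the Witt vectors. Its objects have no automorphisms because $S\neq\emptyset$.

Pass to a tame Galois cover of $U$ that trivializes $\mathcal G$. An object becomes a torsor under a constant group of order prime to $p$, on the complement of an \'etale divisor in a smooth proper curve, with finitely many isomorphisms recording the descent datum and the markings. By \cite[XIII, \S2]{SGA}, the groupoids of such torsors are finite, locally constant in families, and compatible with base change. Hence the moduli problem is represented by a finite \'etale cover.

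Over $\mathbb C$, the Riemann existence theorem identifies this cover with the space of framed covers. The configuration space has a relative normal crossings compactification \cite[Corollary B.1.4]{EL}. The comparison of cohomology, including $H^0$, therefore follows as in \cite[Proposition 7.7]{EVW}.
\end{proof}

If $\cF_\n\ne\emptyset$, then $\n$ is invariant under the action of Frobenius on colors. So the colored configuration space $\Conf_\n$ of $U$ is defined over $\F_q$. The condition that the meridians lie in the classes $c_i$, with type $\n$, is open and closed. Thus Lemma~\ref{l:scheme} gives models over $\F_q$ of the spaces $\Hur^N_\n\to\Conf_\n$. We use the same notation for these models.

\begin{lemma}\label{l:conf}
If $\Conf_\n(\F_q)\neq\emptyset$, then $\#\Conf_\n(\F_q)\gg q^{|\n|}$, uniformly in $\n$.
\end{lemma}

\begin{proof}
A point consists of an effective divisor on $U_{\F_{q^d}}$ for each Frobenius orbit of $d$ colors, such that the sum of all conjugates of these divisors is reduced. Along any sequence of types, pass to a subsequence on which each $n_i$ is constant or tends to infinity, and on which one fixed choice of the bounded divisors always occurs. By Riemann--Roch there are $\gg q^{|\n|}$ choices for the remaining divisors. By the squarefree sieve, the proportion for which the sum is reduced tends to a product of positive local densities. All but finitely many of these are $1-O(q^{-2\deg v})$, so the product is positive.
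\end{proof}

From now on, assume $q>4C_0^2$, where $C_0$ works in Proposition~\ref{p:hom} for all groups of order at most $|M||G|$.

\begin{proposition}\label{p:count}
With the notation above:
\begin{enumerate}
\item Suppose $\Conf_\n(\F_q)\ne\emptyset$. As $m(\n)\to\infty$, every full geometric component of $\Hur^N_\n$ that is stable under Frobenius has $(1+o(1))\#\Conf_\n(\F_q)$ rational points.
\item For every $\n$, there are $O(q^{|\n|})$ pairs $(L,x)$ with $L\in\cF_\n$ and $x\in H^1(K,M_L)$ unramified on $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a smooth variety $Z$ of dimension $|\n|$, the trace formula gives
\[
\#Z(\F_q)=q^{|\n|}\sum_i(-1)^i\operatorname{tr}(\Fr^{-1}\mid H^i(Z_{\overline\F_q})),
\]
where $\Fr$ is geometric Frobenius. By Deligne's theorem, the eigenvalues in degree $i$ have absolute value at most $q^{-i/2}$. By Proposition~\ref{p:hom}(2), the $i$th term of the sum is $O(2^{-i})$ for our Hurwitz schemes. By transfer, the same is true for $\Conf_\n$. By Proposition~\ref{p:hom}(1), the terms for a full component and for $\Conf_\n$ agree when $Ii+J<m(\n)$. With Lemma~\ref{l:conf}, this proves (1).

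A pair $(L,x)$ defines an $M\rtimes G$-torsor. If an inertia generator at a place of $U$ maps to $(y,g)$, then $x$ is unramified there exactly when $y\in(1-g)M$. So each pair in (2) comes from a rational point of $\Hur^M_\n$, for one of finitely many choices of the $R_v$. The estimate above proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{s:proof}

Let $L\in\cF_\n$ with $m(\n)\ge1$. The image of the geometric Galois group in $G\times\Delta$ surjects onto both factors. It also contains inertia elements $(g,1)$ whose classes generate $G$. Hence it is all of $G\times\Delta$.

It follows that the Galois submodules of $M_L$ are exactly the $G\times G_K$-submodules of $M$, and that no subquotient has nonzero geometric invariants. In particular $H^1(K,N_L)\subset H^1(K,M_L)$ for each $N$. Call $x\in H^1(K,N_L)$ \emph{primitive} if it does not come from a proper submodule of $N$.

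\begin{lemma}\label{l:prim}
Each $x\in H^1(K,M_L)$ is a primitive class for a unique $N\subset M$. A class in $H^1(K,N_L)$ is primitive if and only if its geometric monodromy is all of $N\rtimes(G\times\Delta)$. It is unramified on $U$ if and only if its image in $H^1(K,M_L)$ is.
\end{lemma}

\begin{proof}
Let $\pi$ be the kernel of the map from the geometric Galois group to $G\times\Delta$. It is normal in $G_K$, so $N=x(\pi)$ is a submodule. Any submodule from which $x$ comes contains $N$.

The geometric restriction of $x$ modulo $N$ is inflated from $H^1(G\times\Delta,M/N)$. This group vanishes, because $M/N$ has order prime to $|G|$ and has no $G$-invariants. Restriction to the geometric Galois group is injective, since there are no geometric invariants. So $x$ comes from $N$, which proves the first two assertions.

At a place of $U$, inertia acts through some $g\in G$. By coprimality $N/(1-g)N\to M/(1-g)M$ is injective, which proves the third.
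\end{proof}

\begin{theorem}\label{t:local}
Fix $N\subset M$ and classes $x_v\in H^1(K_v,N_{P_v})$ for $v\in S$. Consider the number of primitive classes in $H^1(K,N_L)$ that are unramified on $U$ and restrict to the $x_v$. As $m(\n)\to\infty$, its average over $L\in\cF_\n$ tends to
\[
\frac{1}{\prod_{v\in S}\#H^0(K_v,N_{P_v})}\sum_{b\in\Alt(N)}\exp\Big(2\pi i\sum_{v\in S}Q_{b,v}(x_v)\Big).
\]
\end{theorem}

Summing over $N$ and over $x_v\in\cL_v(N)$ gives Theorem~\ref{t:main}, by Lemma~\ref{l:prim}.

\begin{proof}
Choose $\Gamma$-torsors $R_v$ lifting $P_v$ and representing $x_v$, and form $\Hur^N_\n$ with these local data. Its rational points on full components are triples: an extension $L\in\cF_\n$, a class $x$ as in the statement, and a lift of the marking of $L$. Since $H^0(K,N_L)=0$, each pair $(L,x)$ has exactly $\prod_v\#H^0(K_v,N_{P_v})$ such lifts. The rational points on full components of $\Hur^0_\n$ form $\cF_\n$.

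By Proposition~\ref{p:count}(1), it suffices to prove the following. Over each Frobenius-stable full component $\bar Z$ of $\Hur^0_\n$, the number of Frobenius-stable full components of $\Hur^N_\n$ equals the sum over $b$ in the statement.

For $s\in S(\overline\F_q)$ over $v$, let $K_s$ be the completion of $K\overline\F_q$ at $s$. Let $\Lambda_s$ be the set of isomorphism classes of lifts of $R_v|_{K_s}$ to a $\widehat\Gamma$-torsor. It is a torsor under $H^1(K_s,B)=B(-1)$. The product $\prod_s\Lambda_s$ is the set $\Lambda$ of Definition~\ref{d:inv}. In this description Frobenius acts on $\Lambda$, and hence on the $B(-1)$-torsor $\fB$.

The covers admitting $\lambda$ form the image of the Hurwitz scheme for $\widehat\Gamma$ with local data $\lambda$ and with inertia at $D$ of order prime to $|B|$. Frobenius carries this scheme to the one with local data $\Fr\lambda$. So the bijection of Proposition~\ref{p:comp} is equivariant, and we must count the fixed points on $\fB$.

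The group $H^1(\F_q,B(-1))$ is the group of Frobenius coinvariants of $B(-1)$, so its dual is $\Hom_{G_K}(B,(K^{\rm sep})^\times)=\Alt(N)$. Therefore $\fB$ has $\#\Alt(N)$ fixed points if its class $[\fB]\in H^1(\F_q,B(-1))$ vanishes, and none otherwise.

Let $k_v$ be the residue field at $v$, and choose one $s$ over each $v$. By Shapiro's lemma, $[\fB]$ is the sum of the corestrictions of the classes $[\Lambda_s]\in H^1(k_v,B(-1))$. Under the Hochschild--Serre isomorphism $H^1(k_v,B(-1))\simeq H^2(K_v,B)$, the class $[\Lambda_s]$ is, up to a universal sign, the obstruction to lifting $R_v$ to $\widehat\Gamma$. The group law of $\widehat N$ shows that this obstruction is $\frac12\,x_v\cup x_v$. After applying $b$, corestriction to $H^1(\F_q,\Q/\Z)=\Q/\Z$ becomes the local invariant map. Thus
\[
\langle b,[\fB]\rangle=\pm\tfrac12\sum_{v\in S}Q_{b,v}(x_v).
\]
Since $\Alt(N)$ has odd order, orthogonality of characters finishes the proof.
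\end{proof}

\section{Applications}\label{s:app}

\subsection{Proof of Corollary~\ref{c:ks}}

The limit exists by Theorem~\ref{t:main} applied to $M^\kappa$. For each $N$, the Greenberg--Wiles formula gives $\#\Sel(M_L)\ge\cT(N)$, because the global $H^0$ terms vanish; see \cite[\S2.1]{KS}. This is the lower bound.

For the upper bound, each term of \eqref{e:main} indexed by $N\subset M^\kappa$ has absolute value at most $\cT(N)$. The number of terms is bounded in terms of $|M|^\kappa$. So it suffices to show that $\cT(N)\le\cT_{\max}^\kappa$. Let $N'=N\cap M^{\kappa-1}$, and let $N''\subset M$ be the projection of $N$ to the last factor. For $v\in S$ there is an exact sequence
\[
0\to H^0(K_v,N')\to H^0(K_v,N)\to H^0(K_v,N'')\to\cL_v(N')\to\cL_v(N)\to\cL_v(N''),
\]
in which all modules are twisted by $P_v$. It gives $\cT(N)\le\cT(N')\cT(N'')$, and we conclude by induction. \qed

\subsection{Ordering by height}

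\begin{lemma}\label{l:order}
Fix $m$. Consider the pairs $(L,x)$ in which $L$ is a $G$-extension of height at most $X$ whose type has $m(\n)\le m$, and $x\in H^1(K,M_L)$ is unramified on $U$. Their number is $o(1)$ times the number of all $G$-extensions of height at most $X$.
\end{lemma}

\begin{proof}
Let $w_0$ be the minimum of $w$, and let $a$ be the number of Frobenius orbits of colors of weight $w_0$. These colors generate $G$, so $m(\n)\le m$ forces $n_i\le m$ for one of them. By Proposition~\ref{p:count}(2), the number of pairs is $o(q^{X/w_0}X^{a-1})$. It remains to show that there are $\gg q^{X/w_0}X^{a-1}$ extensions in total.

Let $\n$ be a Frobenius-invariant type supported on the colors of weight $w_0$, whose entries on these colors are positive multiples of a fixed, sufficiently divisible integer. The Hurwitz scheme of connected $G$-covers of $\mathbb P^1$ of type $\n$, unramified and trivialized at $\infty$, has a geometric component defined over $\F_q$. It is the one with lifting invariant $\prod_i[g_i]^{n_i}$, where $g_i\in\bar c_i$; see \cite{Wo} and \cite[\S12]{LWZ}.

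Fix a separable map $h\colon C\to\mathbb P^1$ with $h(S)=\{\infty\}$. On a dense open subset of this component, the branch locus is disjoint from that of $h$. There, the pullback along $h$ is a geometrically connected $G$-cover of $C$ of type $(\deg h)\n$, trivialized along $S$. So for trivial $P_v$, the scheme $\Hur^0_{(\deg h)\n}$ has a Frobenius-stable full component. Summing Proposition~\ref{p:count}(1) and Lemma~\ref{l:conf} over such $\n$ gives the lower bound.
\end{proof}

All $G$-extensions with given completions $P_v$ have the same number of markings. So Lemma~\ref{l:order} lets us pass from limits, or upper bounds, valid for every choice of $(P_v)$ to averages by height.

\subsection{Proof of Theorem~\ref{t:av}}

Let $S$ contain the places of bad reduction. Put $W=A[\ell^\infty]$ and $M(H)=\Hom(H,W)=H^\vee\otimes T_\ell A$, where $H^\vee$ is the Pontryagin dual. The module $M(H)$ is tame because $A[\ell]$ is. The ring $\Z_\ell[G]$ is a product of matrix rings over unramified extensions of $\Z_\ell$, and $W$ is divisible. So for $F=K$ or $F=K_v$ there is an exact sequence
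\[
0\to\Ext^1_G\big(H,W(L\otimes F)\big)\to H^1(F,M(H)_L)\to\Hom_G\big(H,H^1(L\otimes F,W)\big)\to0 .
\]

For $F=K_v$, let $\cL_v$ be the first term. Since $W(L\otimes K_v)$ is finite, $\#\cL_v=\#H^0(K_v,M(H)_L)$. For $v\notin S$, unramified classes die in $H^1(L\otimes K_v,W)$ by Lang's theorem. Comparing orders shows that $\cL_v$ is the unramified subgroup.

For $F=K$ and $m(\n)\ge1$, the group $G$ acts trivially on $W(L)$, so the first term vanishes. As $\ell\ne p$, the group $\Sel_{\ell^\infty}(A/L)$ consists of the everywhere locally trivial classes. Hence
\[
\Sel(M(H)_L)=\Hom_G\big(H,\Sel_{\ell^\infty}(A/L)\big).
\]
For arbitrary $\n$ the left side surjects onto the right side, so Lemma~\ref{l:order} applies.

By absolute irreducibility and Nakayama's lemma, $\Z_\ell[G_K]\to\operatorname{End}(T_\ell A)$ is surjective. So the submodules of $M(H)$ are the $M(H')$ for quotients $H'$ of $H$, and primitive classes correspond to injections. For the same reason, every equivariant pairing on $M(H)$ is the tensor product of the Weil pairing with a $G$-invariant pairing on $H^\vee$. It is alternating exactly when the latter is symmetric. Thus
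\[
\#\Alt(M(H))=\#(\Sym^2H^\vee)_G=\#(\Sym^2H)^G .
\]

Finally, we check that $Q_{b,v}$ vanishes on $\cL_v$. The Cartier dual of $M(H)$ is $M(H^\vee)$, and $b$ corresponds to the map $M(H)\to M(H^\vee)$ induced by a map $H^\vee\to H$. This map respects the local conditions. The local conditions for $H$ and $H^\vee$ are orthogonal: by additivity it suffices to take $H=(\Z/\ell^k)[G]$, where this is Tate's local duality for $A$. Summing Theorem~\ref{t:local} over $x_v\in\cL_v$ now gives $\#\Alt(M(H))$ for every choice of $(P_v)$. \qed

\subsection{Proof of Theorem~\ref{t:rank}}

Choose a prime $\ell\ge5$ with $\ell\ne p$, $\ell\equiv1\bmod|G|$ and $3|G|/(\ell-1)<\epsilon$. By \cite[Theorem 1.1]{CH}, if $\ell$ is large in terms of the genus of $C$, the geometric monodromy of $E[\ell]$ is $\mathrm{SL}_2(\F_\ell)$. Such an $\ell$ can be bounded in terms of $|G|$, $\epsilon$ and the genus. The module $E[\ell]$ is tame because $p\ge5$. Each irreducible $\rho$ has a model over $\Z_\ell$, whose reduction $\bar\rho$ is absolutely irreducible and is orthogonal exactly when $\rho$ is.

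Let $V=H^1(C_{\overline\F_q},j_*(V_\ell E\otimes\rho^\vee)_L)$, where $j$ is the inclusion of the generic point. Let $k_\rho$ and $r_\rho$ be the dimensions of the eigenspace and the generalized eigenspace of $\Fr$ on $V$ for the eigenvalue $1$. We use the following standard facts; see \cite{Sch}. The order of vanishing of $L(E,\rho,s)$ at $s=1$ is $r_\rho$. The multiplicity of $\rho$ in the rational Tate module of $\Sel_{\ell^\infty}(E/L)$ is $k_\rho$, and this bounds its multiplicity in $E(L)\otimes\mathbb C$.

In particular, there are at least $\ell^{k_\rho}-1$ injections of $\bar\rho$ into $\Sel_{\ell^\infty}(E/L)$. By Theorem~\ref{t:av}, the average number of injections is $\ell$ if $\rho$ is orthogonal and $1$ otherwise. Discarding a set of upper density at most $1/(\ell-1)$ for each $\rho$, we may assume that $k_\rho\le1$ in the first case and $k_\rho=0$ in the second.

If $k_\rho=0$, then $r_\rho=0$. If $\rho$ is orthogonal, $\Fr$ preserves a nondegenerate symmetric form on $V$. Its unipotent Jordan blocks of even size then occur in pairs, so $k_\rho\equiv r_\rho\bmod2$. The root number is $(-1)^{r_\rho}$. This proves everything except the assertion about simple zeros.

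For that assertion, also take $\ell>\deg j(E)$, and let $\rho$ be orthogonal. Put $\mathsf T=T_\ell E\otimes\rho^\vee$ and $M_1=\mathsf T/\ell$. At each place, an inertia generator acts on $\mathsf T_L$ as the product of an element of order prime to $\ell$ and a commuting unipotent element coming from $T_\ell E$. By the theory of the Tate curve, the latter is either trivial or nontrivial modulo $\ell$. So taking inertia invariants commutes with reduction modulo $\ell$. There are no geometric invariants or coinvariants when $m(\n)\ge1$. Hence $\overline V=H^1(C_{\overline\F_q},j_*(M_1)_L)$ is the reduction of a Frobenius-stable lattice in $V$. If $r_\rho\ge2$, the kernel of $(\Fr-1)^2$ on $\overline V$ therefore has at least $\ell^2$ elements.

Let $R=\F_\ell^2$, with $G_K$ acting through $\operatorname{Gal}(\overline\F_q/\F_q)$ by a nontrivial unipotent matrix. Put $M_2=M_1\otimes R$, with unramified local conditions everywhere. Then
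\[
\Sel((M_2)_L)=(\overline V\otimes R)^{\Fr}\simeq\ker\big((\Fr-1)^2\mid\overline V\big).
\]
The group $G\times\Delta$ acts absolutely irreducibly on $M_1$. So the submodules of $M_2$ are $0$, $M_1$ and $M_2$. All three inherit the unramified conditions, and so have Tamagawa ratio $1$. We have $\#\Alt(M_1)=\ell$. The group $\Alt(M_2)$ is the space of Frobenius-invariant symmetric forms on $R$, which also has $\ell$ elements.

By Theorem~\ref{t:main}, the average size of this Selmer group is at most $1+2\ell$. So $r_\rho\ge2$ with upper density at most $2\ell/(\ell^2-1)\le 2/(\ell-1)$. Altogether we have discarded upper density at most $3|G|/(\ell-1)<\epsilon$. \qed

\section{Further questions}\label{s:q}

Our bound on $q$ grows with $|M|$, so for a fixed $q$ we obtain only finitely many moments. This is why $\epsilon$ appears in Theorem~\ref{t:rank}. If Theorem~\ref{t:av} held for infinitely many $\ell\equiv 1\bmod |G|$ at a fixed $q$, the exceptional set for non-vanishing would have density zero.

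The right side of \eqref{e:main} also makes sense over a number field, once $S$ contains the archimedean places and the places dividing $|M||G|$. Does the formula hold there, after removing the extensions that are not linearly disjoint from the field cut out by $M$ and the roots of unity?

Finally, it would be interesting to remove the hypotheses on $M$. If $|M|$ is even, the forms $Q_{b,v}$ should be replaced by quadratic refinements. If $|M|$ and $|G|$ have a common factor, the ramified primes of $L$ contribute to the Tamagawa ratios, and the average can be unbounded. If $M$ is wildly ramified, the lift to characteristic zero in Lemma~\ref{l:scheme} need not exist.

\begin{thebibliography}{BKLOS}

\bibitem[BKLOS]{BKLOS} M. Bhargava, Z. Klagsbrun, R. Lemke Oliver and A. Shnidman, \emph{3-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field}, Duke Math. J. 168 (2019).

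\bibitem[CH]{CH} A. C. Cojocaru and C. Hall, \emph{Uniform results for Serre's theorem for elliptic curves}, Int. Math. Res. Not. (2005).

\bibitem[CD]{CD} L. Cowland Kellock and V. Dokchitser, \emph{Root numbers and parity phenomena}, arXiv:2303.07883.

\bibitem[DFK]{DFK} C. David, J. Fearnley and H. Kisilevsky, \emph{Vanishing of $L$-functions of elliptic curves over number fields}, in Ranks of elliptic curves and random matrix theory, Cambridge Univ. Press, 2007.

\bibitem[EL]{EL} J. Ellenberg and A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, arXiv:2310.16286.

\bibitem[ELS]{ELS} J. Ellenberg, W. Li and M. Shusterman, \emph{Nonvanishing of hyperelliptic zeta functions over finite fields}, Algebra Number Theory 14 (2020).

\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

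\bibitem[FV]{FV} M. Fried and H. V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. 290 (1991).

\bibitem[SGA1]{SGA} A. Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224.

\bibitem[Ka]{Ka} N. Katz, \emph{Twisted $L$-functions and monodromy}, Ann. of Math. Studies 150, 2002.

\bibitem[KS]{KS} P. Koymans and A. Smith, \emph{Tamagawa ratios and unbounded Selmer moments}, arXiv:2606.31649.

\bibitem[LL1]{LL1} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem[LL2]{LL2} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.

\bibitem[LWZ]{LWZ} Y. Liu, M. M. Wood and D. Zureick-Brown, \emph{A predicted distribution for Galois groups of maximal unramified extensions}, Invent. Math. 237 (2024).

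\bibitem[LS]{LS} D. Loughran and T. Santens, \emph{Malle's conjecture and Brauer groups of stacks}, arXiv:2412.04196.

\bibitem[PR]{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem[Sam]{Sam} E. Samperton, \emph{Schur-type invariants of branched $G$-covers of surfaces}, in Topological phases of matter and quantum computation, Amer. Math. Soc., 2020.

\bibitem[San]{San} T. Santens, \emph{The leading constant in Malle's conjecture over function fields}, arXiv:2512.12838.

\bibitem[SW]{SW} W. Sawin and M. M. Wood, \emph{Conjectures for distributions of class groups of extensions of number fields containing roots of unity}, arXiv:2301.00791.

\bibitem[Sch]{Sch} P. Schneider, \emph{Zur Vermutung von Birch und Swinnerton-Dyer \"uber globalen Funktionenk\"orpern}, Math. Ann. 260 (1982).

\bibitem[Sm]{Sm} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, J. Amer. Math. Soc. 39 (2026).

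\bibitem[Wo]{Wo} M. M. Wood, \emph{An algebraic lifting invariant of Ellenberg, Venkatesh, and Westerland}, Res. Math. Sci. 8 (2021).

\end{thebibliography}

\end{document}
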